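\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\ns{{}^*\!}

\begin{document}

\title{Weakly random $\sigma$-algebras and weak continuity of products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when weak limits commute with products of functions that factor through real analytic maps. For any number of maps, in any dimension, the only obstruction is a local additive relation between functions of these maps. As a consequence we answer Szegedy's question on weakly random $\sigma$-algebras for all analytic $\sigma$-algebras: weak convergence implies cut norm convergence unless some non-constant function $a(x)+b(y)$ is locally measurable. We also extend the trilinear compensated compactness theorem of Joly, M\'etivier and Rauch to any number of analytic vector fields, and we find all configurations on the sphere whose densities are weakly continuous.
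\end{abstract}

\tableofcontents

\section{Introduction}

A uniformly bounded sequence of kernels on $V\times V$ always has a weakly convergent subsequence. Graph limit theory needs convergence in the cut norm, which is much stronger. Szegedy \cite{Sz} found that the two notions agree for isometry invariant kernels on a sphere of dimension at least two, and that they differ on the circle. He called a $\sigma$-algebra $\cB$ on $V\times V$ \emph{weakly random} if they agree for bounded $\cB$-measurable kernels, and he asked for a characterization of such $\sigma$-algebras. His examples come from group actions, as does the later work of Lov\'asz and Szegedy \cite{LSz} and of Chirvasitu \cite{Chi}.

We answer the question for every $\sigma$-algebra generated by a real analytic map $\Phi(x,y)$, with no symmetry assumption. On the circle the kernels $e^{in(x-y)}$ tend to zero weakly but not in the cut norm. The same construction works whenever a non-constant function of $\Phi(x,y)$ has the form $a(x)+b(y)$ on an open set, with $a$ and $b$ analytic. We prove that in every other case the $\sigma$-algebra is weakly random (theorem \ref{wr}).

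The cut norm tests a function of $\Phi(x,y)$ against a function of $x$ and a function of $y$, so this is a statement about three factors. Our main result, theorem \ref{main}, allows any number. Let $\pi_1,\dots,\pi_k$ be analytic maps on a manifold, with targets of arbitrary dimensions. \emph{The product of bounded functions $f_j\circ\pi_j$ is a weakly continuous function of its factors if and only if the equation $\sum_j a_j\circ\pi_j=0$ has only constant local analytic solutions.}

Several cases of this were known. The case $k=2$ is the compactness of Radon transforms under H\"ormander's bracket condition; see Christ, Nagel, Stein and Wainger \cite{CNSW}. The case of three scalar maps on the plane is the theorem of Joly, M\'etivier and Rauch \cite{JMR}, which Christ \cite{C1} made quantitative. Christ \cite{C2} treated four scalar maps on the plane under auxiliary hypotheses. Tao's theorem on expanding polynomials \cite{Tao} is a finite field relative of the case of three scalar maps. Castro-Silva \cite{CS} proved weak continuity for densities of non-degenerate configurations of at most $n$ points on $S^n$. As far as we know, the criterion was open already for four scalar maps on the plane.

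The proof is an induction on $k$ carried out in an ultrapower. At a single scale of oscillation, the induction hypothesis forces the relevant spectral measures to be atomic. These are the usual measures of microlocal compactness theory (compare \cite{Ta,Ge}). Their atoms solve a linear functional equation on a set of positive measure, a connection that is also central in \cite{C1,C2}. An iteration in the style of Campanato \cite{Ca} shows that the solutions are piecewise analytic. They are $1$-forms which need not be closed, so we treat them as connections and carry them to larger scales, where their curvature removes them. An energy argument joins the scales together. We use $\mathcal D$-modules to control the analytic solutions, an idea known from web geometry \cite{He}.

Unlike \cite{C1,C2}, the method gives no rate of convergence. It also does not apply to $\sigma$-algebras without analytic structure.

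\subsection{Analytic $\sigma$-algebras}

Let $M$ be a real analytic manifold with a probability measure that is equivalent to Lebesgue measure in charts. A $\sigma$-algebra on $M$ is \emph{analytic} if it is generated by a measurable map into a Euclidean space which is real analytic on an open set of full measure. Semialgebraic maps are examples. Weak convergence refers to $L_2$, and $e(t)=e^{2\pi it}$.

\begin{definition} Let $\cB_1,\dots,\cB_k$ be $\sigma$-algebras on $M$.
\begin{enumerate}
\item They are \emph{free} if the following holds. Whenever $u_1,\dots,u_k$ are real analytic functions on a connected open set $U$, each $u_j$ agrees on $U$ with a $\cB_j$-measurable function, and $\sum_ju_j=0$, then every $u_j$ is constant.
\item They are \emph{weakly independent} if the following holds. Whenever $f_{j,i}$ is $\cB_j$-measurable, $|f_{j,i}|\le1$, and $f_{j,i}\to f_j$ weakly as $i\to\infty$, then $\prod_jf_{j,i}\to\prod_jf_j$ weakly.
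\end{enumerate}
\end{definition}

\begin{lemma}\label{nec} Weakly independent $\sigma$-algebras are free.
\end{lemma}

\begin{proof} Suppose that $\sum u_j=0$ on $U$ and that $u_1$ is not constant. Extend $u_j$ to a real $\cB_j$-measurable function, put $f_{j,i}=e(iu_j)$ for $i=1,2,\dots$, and pass to weakly convergent subsequences. The product equals $1$ on $U$. The limit of $f_{1,i}$ vanishes on $U$, because $du_1\ne0$ almost everywhere there.
\end{proof}

The converse is a local problem. Let $\cB_1,\dots,\cB_k$ be free and analytic, generated by maps $\pi_j$. Near almost every point $m_0$, each $\pi_j$ has constant rank and can be regarded as a submersion onto its image. Put $V_j=\ker d\pi_j$. Near almost every $m_0$ we also have:

\medskip
\noindent(H) \emph{For $i\ne j$, the sections of $V_i$ and $V_j$ and their iterated brackets span the tangent space at every point.}
\medskip

\noindent Indeed, the span has constant dimension off a proper analytic subset. If this dimension were not full, the Frobenius theorem would give a non-constant analytic $u$ which is locally a function of $\pi_i$ and also of $\pi_j$. Then $u+(-u)=0$ would contradict freeness.

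Until theorem \ref{main} we therefore use the following setting. The set $M$ is a small ball around $m_0$ in $\R^n$. The maps $\pi_j:M\to X_j$ are submersions into balls $X_j\subset\R^{n_j}$ and satisfy (H). All these data extend analytically to neighbourhoods of the closures. We use Lebesgue measures and write $x_j=\pi_j(m)$. The fibres of $\pi_j$ carry the measures that disintegrate $dm$ over $dx_j$, and their masses are bounded. The letter $\varphi$ denotes any smooth function $M\to[0,1]$ with compact support, and
$$T(f_1,\dots,f_k)=\int_M\varphi(m)\prod_jf_j(x_j)\,dm.$$
We have to show that $T$ is weakly continuous on the product of the unit balls of the spaces $L_\infty(X_j)$. Statements made for the indices $1$ and $2$ apply to any two distinct indices.

\subsection{Paths}

A \emph{path} of length $L$ is a sequence $m_1,\dots,m_L$ in $M$ with $\pi_2(m_1)=\pi_2(m_2)$, $\pi_1(m_2)=\pi_1(m_3)$, and so on alternately. Its \emph{nodes} are $y_0=\pi_1(m_1)$, $y_1=\pi_2(m_1)$, $y_2=\pi_1(m_2),\dots,y_L$. Thus $y_{i-1}$ and $y_i$ are the two images of $m_i$. Paths form an analytic manifold, on which the fibre measures define a smooth measure.

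A path is \emph{regular} if the map $(y_0,y_L)$ is a submersion there. A \emph{chain} along a path is a sequence of covectors $\xi_i$ at $y_i$ such that the pullbacks of $\xi_{i-1}$ and $\xi_i$ to $m_i$ add up to zero for each $i$. By linear duality, a path is regular if and only if it has no non-zero chain.

For a bounded function $a$ on $M$, define $S_a:L_2(X_2)\to L_2(X_1)$ by
$$\int f_1\,S_af_2=\int_Ma(m)f_1(x_1)f_2(x_2)\,dm.$$
For even $L$ the operator $(S_aS_a^*)^{L/2}$ is an integral over paths with weight $a(m_1)\overline{a(m_2)}\cdots\overline{a(m_L)}$.

\begin{lemma}\label{paths} The following hold.
\begin{enumerate}
\item If $L\ge n$, then for every $y_0$ almost every path starting at $y_0$ is regular.
\item Let $W_j(x)\subseteq T_x^*X_j$ be measurable fields of subspaces. If $\pi_1^*W_1=\pi_2^*W_2$ on a set $E\subseteq M$, then both are zero almost everywhere on $E$.
\item For every $\epsilon>0$ there is $C_\epsilon$ such that all $u,v\ge0$ satisfy
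$$\int\varphi\,u(x_1)v(x_2)\,dm\le\epsilon\|u\|_2\|v\|_2+C_\epsilon\|u\|_1\|v\|_1.$$
\end{enumerate}
\end{lemma}

\begin{proof} Fix $y_0$. Near almost every path from $y_0$, each map $y_i$ has constant rank, so its image is a germ of a submanifold $Y_i$. Near $m_{i+1}$, the preimage of $Y_i$ in $M$ is contained in the preimage of $Y_{i+1}$. If the codimensions are equal, the preimages coincide and are tangent to both $V_1$ and $V_2$. By (H) the codimension is then zero. So the codimension drops at each step until it vanishes, which proves 1.

Suppose that the subspaces in 2 are non-zero on a set $E'\subseteq E$ of positive measure. The operator $S_a$ with $a=1_{E'}$ is not zero, so no power of $S_aS_a^*$ is zero. Hence the paths of length $2n$ inside $E'$ have positive measure. Each of them has a non-zero chain, contradicting 1.

For 3, insert in the path integral for $(S_\varphi S_\varphi^*)^n$ continuous cutoffs which are compactly supported in the set of regular paths and increase to $1$ there. The resulting operators have bounded kernels. The row sums of the remainders are continuous in $y_0$ and decrease to $0$ by 1. By Dini's theorem and Schur's test, the remainders tend to $0$ in norm. So $S_\varphi$ is compact, and it is within $\epsilon$ of an operator with a bounded kernel.
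\end{proof}

\subsection{Relations between $1$-forms}

A \emph{relation} on an open set is a tuple of real analytic $1$-forms $\alpha_1,\dots,\alpha_k$ with sum zero, such that $\alpha_j$ is locally a pullback under $\pi_j$. We write $J^l\beta(x)$ for the $l$-jet of $\beta$ at $x$.

We use two facts about coherent analytic $\mathcal D$-modules \cite{Ka}. The first is the theorem of Sato, Kawai and Kashiwara: the ideal of the characteristic variety, and hence of each irreducible component, is closed under Poisson brackets. The second is that a module whose characteristic variety lies in the zero section is locally isomorphic to $\mathcal O^q$ for some $q$.

\begin{lemma}\label{finite} Assume (H). After shrinking $M$ and the $X_j$, there is a finite dimensional space $\cA$ of tuples $A=(A_1,\dots,A_k)$, where $A_j$ is an analytic $1$-form on $X_j$ and $\sum\pi_j^*A_j=0$, with the following properties. Here $\cA_j$ denotes the space of $j$-th components.
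\begin{enumerate}
\item Every relation on a connected open subset of $M$ comes from an element of $\cA$.
\item There are $l,N_0,C$ such that $|A_j|\le C|J^lA_j(x)|$ for all $A_j\in\cA_j$ and $x\in X_j$. Moreover, for all smooth forms $\beta_j$ on $X_j$ and all $m\in M$, some $A\in\cA$ satisfies
$$\sum_j|J^l(\beta_j-A_j)(x_j)|\le C\Bigl|J^{N_0}\Bigl(\sum_j\pi_j^*\beta_j\Bigr)(m)\Bigr|.$$
\end{enumerate}
\end{lemma}

\begin{proof} Relations are the solutions of a linear system. Its equations say that $\sum\alpha_j=0$, and that the contraction and the Lie derivative of $\alpha_j$ with each member of a frame of $V_j$ vanish. Let $\cN$ be the $\mathcal D$-module of this system on a complex neighbourhood of $m_0$. Let $\cN_j$ be the submodule generated by the components of $\alpha_j$.

The characteristic variety of $\cN_j$ lies in $V_j^\perp$. Since $\cN_j\subseteq\sum_{i\ne j}\cN_i$, it also lies in $\bigcup_{i\ne j}V_i^\perp$. So each irreducible component lies in some $V_i^\perp\cap V_j^\perp$. By the first fact the symbols of all iterated brackets vanish on the component, and by (H) it lies in the zero section. Hence $\cN=\sum\cN_j$ is isomorphic to $\mathcal O^q$ near $m_0$. Thus solutions form a constant sheaf of finite rank. Near $m_0$ their components descend to the $X_j$, which proves 1.

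Choose $l$ so that the $l$-jet at $\pi_j(m_0)$ is injective on $\cA_j$ for each $j$. Represent the standard basis of $\mathcal O^q$ by differential operators $E_1,\dots,E_q$. A complex solution $A$ is determined by the constants $E_iA$, and these can be prescribed freely. In $\cN$, each derivative of order at most $l$ of a component equals $\sum c_iE_i$ with analytic coefficients $c_i$. The tuple $\beta=(\pi_j^*\beta_j)$ satisfies all equations except the first. So these identities hold for $\beta$ up to fixed differential operators applied to $\sum\pi_j^*\beta_j$. The real part of the solution with $E_iA=(E_i\beta)(m)$ therefore satisfies 2 on a small enough ball.
\end{proof}

Closed forms on a ball are exact. Freeness therefore gives
\begin{equation}\label{inj}
A\mapsto(dA_1,\dots,dA_k)\quad\text{is injective on }\cA.
\end{equation}

\subsection{Smoothness at small scales}

We work in a countably saturated nonstandard extension and use Loeb measures \cite{LW}. We write $O(t)$ for a quantity bounded by a standard multiple of $t$. We write $s=o(t)$ or $s\ll t$ if $s/t$ is infinitesimal. Bounded internal measurable functions are identified with their standard parts, and every bounded Loeb measurable function arises in this way. A \emph{scale} is a number $r\in\ns(0,1]$.

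Let $\cV$ be a standard finite dimensional space of analytic functions or forms on a ball or box. We use two elementary facts without further comment.
\begin{itemize}
\item A non-zero $A\in\ns\cV$ equals $|A|(A^0+o(1))$, where $A^0$ is standard and non-zero almost everywhere.
\item If a standard linear map sends $A$ to a vector of size $O(t)$, then $A$ is within $O(t)$ of the extension of its kernel.
\end{itemize}

Let $X$ be a ball or box, and let $A\in\ns\cV$ be a real $1$-form. An internal function $a=O(1)$ is \emph{$(A,r)$-smooth} if
$$|da-2\pi i\,aA|=O(1/r).$$
Let $H(A,r)$ be the closure of these functions in the Loeb space $L_2(\ns X)$. Multiplying functions adds the forms, and conjugation changes their sign. Fix an even smooth bump function $\chi\ge0$ with integral $1$, and let $\chi_\rho$ be its normalized dilate. Put
$$R_{A,\rho}f(x)=\int_X\chi_\rho(y-x)\,e\Bigl(-\int_x^yA\Bigr)f(y)\,dy,$$
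where $A$ is integrated along the segment. This operator is self adjoint, and it is a contraction on $L_2$ and on $L_\infty$.

\begin{lemma}\label{smooth} The following hold.
\begin{enumerate}
\item Let $\partial$ be a coordinate field with $|A(\partial)|\gg1/r$. Then $\int ag=0$ whenever $a\in H(A,r)$ and $g$ is bounded and constant along $\partial$. Consequently $H(A,r)$ and $H(A',r)$ are equal if $|A-A'|=O(1/r)$ and orthogonal otherwise.
\item If $H(A,r)\ne0$, then $|dA|=O(r^{-2})$.
\item If $|dA|=O(r^{-2})$, then $R_{A,\epsilon r}$ sends bounded functions to $(A,r)$-smooth ones for each standard $\epsilon>0$. As $\epsilon\to0$ it converges strongly to the projection $P_{A,r}$ onto $H(A,r)$.
\item A bounded function lies in $H(0,r)$ if and only if it is unchanged almost everywhere by each translation of length $o(r)$.
\end{enumerate}
\end{lemma}

\begin{proof} For 1, write $A(\partial)=\Lambda(b+o(1))$ with $\Lambda\gg1/r$ and $b\ne0$ standard. Take a standard smooth cutoff compactly supported in $\{b\ne0\}$. On its support, an $(A,r)$-smooth function satisfies $a=\partial a/(2\pi iA(\partial))+o(1)$. Integrate by parts and let the cutoff tend to $1$.

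For 2, suppose that $dA=\Lambda(\Omega+o(1))$ with $\Lambda\gg r^{-2}$ and $\Omega\ne0$. Take a coordinate square of side $c\Lambda^{-1/2}$, where $c$ is small and standard. Parallel transport around it changes an $(A,r)$-smooth function by $o(1)$. It also multiplies the function by $e(\pm c^2\Omega_{pq}(x))+o(1)$. For suitable $p,q$ this factor differs from $1$ almost everywhere, so the function vanishes.

For 3, Stokes' theorem gives $d_x\int_x^yA=-A(x)+O(|y-x||dA|)$, which proves the smoothness. So $R_{A,\epsilon r}$ has range in $H(A,r)$, and by self adjointness it kills the orthogonal complement. On $(A,r)$-smooth functions it tends to the identity.

In 4 one direction is clear. Conversely, invariance and overspill give $R_{0,\epsilon r}f\to f$.
\end{proof}

The space $H(0,r)$ is the $L_2$ space of a $\sigma$-algebra, which we denote by $\cL(r)$. The $\cL(1)$-measurable functions are the standard measurable functions. The conditional expectation $f^\circ=\E(f|\cL(1))$ is the standard part of $f$ in the weak topology. Hence the maps $\pi_j$ with $j\in J$ generate weakly independent $\sigma$-algebras if and only if all bounded $f_j$ satisfy
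\begin{equation}\label{indep}
\Bigl(\prod_{j\in J}f_j\circ\pi_j\Bigr)^\circ=\prod_{j\in J}f_j^\circ\circ\pi_j.
\end{equation}

\begin{definition} Let $F_j(r)$ be the closed span of the spaces $H(A,r)$ on $X_j$ with $A\in\ns\cA_j$.
\end{definition}

The space $F_j(r)$ is the closure of a conjugation invariant algebra of bounded functions containing $1$. So the projection onto it is a conditional expectation. The spaces $F_j(r)$ decrease as $r$ grows.

By lemma \ref{smooth}, a bounded $f\in F_j(r)$ is an orthogonal sum of countably many bounded \emph{components} $P_{A,r}f$. In $T$ we may replace such functions, one after another, by finite sums of components, with arbitrarily small error. If the bounded functions $f_j\in H(A_j,r)$ satisfy $T(f_1,\dots,f_k)\ne0$, then lemma \ref{smooth} gives $\sum\pi_j^*A_j=O(1/r)$. In that case
\begin{equation}\label{res}
(A_1,\dots,A_k)\in\ns\cA+O(1/r).
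\end{equation}

\subsection{Two rough factors}

\begin{lemma}\label{pair} Let $B=\sum_{j\ge3}\pi_j^*A_j$ with $A_j\in\ns\cA_j$, and let $a\in H(B,r)$ on $M$. Suppose that $f_1,f_2$ are bounded and
$$\int\varphi\,a\,f_1(x_1)f_2(x_2)\,dm\ne0.$$
Then $f_1$ is not orthogonal to $F_1(r)$. If $B=0$, it is not orthogonal to $H(0,r)$.
\end{lemma}

\begin{proof} We may assume that $a$ is $(B,r)$-smooth. Put $L=2n+2$ and $S=S_{\varphi a}$. Since $S^*\bar f_1\ne0$, the quadratic form of $(SS^*)^{L/2}$ is positive at $\bar f_1$. By lemma \ref{paths} and a partition of unity, there is a standard box of paths, with coordinates $(y_0,y_L,w)$, such that
\begin{equation}\label{box}
\int f_1(y_0)\overline{f_1(y_L)}\,\tilde a(y_0,y_L,w)\,dy_0\,dy_L\,dw\ne0.
\end{equation}
Here $\tilde a$ is compactly supported and $(\tilde B,r)$-smooth, where $\tilde B=\sum_i(-1)^{i-1}m_i^*B$. By lemma \ref{smooth}, the $w$-components of $\tilde B$ are $O(1/r)$. After changing $A_3,\dots,A_k$ by $O(1/r)$, we may assume that these components vanish.

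We claim that $(A_3,\dots,A_k)$ then extends to an element of $\ns\cA$. By transfer it is enough to prove this for standard tuples. The form $\tilde B$ vanishes on all variations fixing $y_0$ and $y_L$. So there are Lagrange multipliers $\xi_i$ at the nodes such that $B(m_i)$ is the sum of the pullbacks of $\xi_{i-1}$ and $\xi_i$.

Let $i\in\{n,n+1\}$. Near a generic path, the parts before and after $y_i$ are both regular. The difference of two systems of multipliers is a chain, so either part determines $\xi_i$, analytically. The two parts vary independently when $y_i$ is fixed. Hence $\xi_i$ is locally an analytic function of $y_i$ alone. The equation at $m_{n+1}$ is now a relation on an open set, and lemma \ref{finite} proves the claim.

We thus have $B=-\pi_1^*A_1-\pi_2^*A_2$, where we take $A_1=A_2=0$ if $B=0$. The sum defining $\tilde B$ telescopes to $y_L^*A_1-y_0^*A_1$. So for fixed $y_L$ and $w$, the conjugate of $\tilde a$ is $(A_1,r)$-smooth in $y_0$. By (\ref{box}), $f_1$ is not orthogonal to $H(A_1,r)$.
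\end{proof}

\begin{corollary}\label{pairind} For every scale $r$ and all bounded $f_1,f_2$,
$$\E\bigl(f_1(x_1)f_2(x_2)\,|\,\cL(r)\bigr)=\E(f_1|\cL(r))(x_1)\ \E(f_2|\cL(r))(x_2).$$
\end{corollary}

We will apply the next lemma to conditional distributions.

\begin{lemma}\label{const} If pairwise independent random vectors $Z_1,\dots,Z_k$ have a constant sum $c$, then each of them is almost surely constant.
\end{lemma}

\begin{proof} Choose $t$ with $\sum_j\mathbb P(|Z_j|>t)\le1/2$. If $|Z_i|>|c|+kt$, then $|Z_j|>t$ for some $j\ne i$. So the probability $p$ of the first event satisfies $p\le p/2$. Hence the $Z_i$ are bounded, and their variances add up to zero.
\end{proof}

\subsection{Measurable relations}

In this part and the next we assume that $k\ge3$ and that (\ref{indep}) holds for every set $J$ of $k-1$ indices.

Let $\mathcal W$ be the quotient of $\sum_j\pi_j^*\cA_j$ by $\pi_k^*\cA_k$, with a Euclidean norm. For $j<k$ let $L_j:\cA_j\to\mathcal W$ be the natural map. It is injective by part 2 of lemma \ref{paths}.

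\begin{lemma}\label{popular} For every $\delta>0$ there is $\eta>0$ with the following property. Let $t>0$, and for $j<k$ let $\mu_{j,x}$ be measures on $\cA_j$ of mass at most $1$, measurable in $x\in X_j$. Suppose that
$$\int_M\Bigl(\bigotimes_{j<k}\mu_{j,x_j}\Bigr)\Bigl\{\Bigl|\sum_{j<k}L_jA_j\Bigr|\le t\Bigr\}\,dm\ge\delta.$$
Then the measure $\nu=\int\mu_{1,x}\,dx$ gives mass at least $\eta$ to some ball of radius $t$.
\end{lemma}

\begin{proof} By scaling we may take $t=1$. Let $\zeta$ be a standard Gaussian vector in $\mathcal W$, and put $g_j(x)=\int e^{i(\zeta,L_jA)}\,d\mu_{j,x}(A)$. The Gaussian has a positive Fourier transform, so
$$\E_\zeta\int_M\prod_{j<k}g_j(x_j)\,dm\ge\delta/2.$$
By weak independence and weak compactness, there are a constant $C$ and finitely many functions $\psi_s$ with $|\psi_s|\le1$, depending only on $\delta$, such that
$$\Bigl|\int_M\prod_{j<k}g_j(x_j)\,dm\Bigr|\le\frac\delta4+C\sum_s\Bigl|\int g_1\psi_s\Bigr|^2$$
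for all functions $g_j$ bounded by $1$. Finally,
$$\E_\zeta\Bigl|\int g_1\psi_s\Bigr|^2\le\iint e^{-|L_1(A-A')|^2/2}\,d\nu(A)\,d\nu(A').$$
Since $L_1$ is injective, this is at most a constant times the supremum of the masses of unit balls.
\end{proof}

\begin{proposition}\label{rigid} Let $\alpha_j$ be measurable $1$-forms on $X_j$ with $\sum\pi_j^*\alpha_j=0$ on a set $E$ of positive measure. Then there is $A\in\cA_1$ such that $\alpha_1(x_1)=A(x_1)$ on a subset of $E$ of positive measure.
\end{proposition}

\begin{proof} We may assume that the $\alpha_j$ are bounded and that $\varphi=1$ on $E$. Put $\delta=|E|/(2\sum|X_j|)$. Cycling through the indices $j$, repeatedly delete from $E$ all fibres of $\pi_j$ that meet it in measure less than $\delta$. At most half of $E$ is lost. So we may assume that there are sets $Y_j\supseteq\pi_j(E)$ such that every fibre over $Y_j$ meets $E$ in measure at least $\delta$.

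Put $N=N_0+2$. Unless stated otherwise, polynomials have degree at most $N$. Let $G_j(h,K)$ be the set of $x\in Y_j$ for which there is a polynomial form $Q$ such that
\begin{itemize}
\item the coefficients of $Q$ are at most $Kh^{-1/2}$, and
\item $|\alpha_j-Q|\le Kh^N$ at $x$ and on at least $2/3$ of the ball $B(x,h)$.
\end{itemize}
Let $\cP(h,K)$ be the statement $\sum_j|Y_j\setminus G_j(h,K)|\le\kappa$. The standard constant $\kappa>0$ is chosen in step 1.

In steps 1 and 2 we assume $\cP(h,K)$, where $h$ is infinitesimal and $K>0$ is any nonstandard number. Put $\omega=Kh^N$. ``Near $x$'' will mean at distance $O(h)$ from $x$. We use three observations.
\begin{itemize}
\item Almost every point near almost every point of $\ns E$ lies in $\ns E$. The same holds for $\ns Y_j$.
\item A polynomial which is $O(\omega)$ on a non-infinitesimal fraction of $B(x,h)$ is $O(\omega)$ near $x$.
\item If $Q$ has coefficients $O(Kh^{-1/2})$, then near any point $\pi_j^*Q$ is within $o(\omega)$ of its Taylor polynomial.
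\end{itemize}

\emph{Step 1: almost every point is good.} Let $B_j$ be the set of points of $\ns Y_j$ that lie in no $G_j(h,CK)$ with $C$ standard. Put $\beta=\sum|B_j|$, so $\beta\le\kappa$. We show that $\beta=0$.

For $x\in\ns Y_j\setminus B_j$ choose a corresponding polynomial $Q_x$. If two such points are within $ch$, for a small constant $c$, their sets of approximation overlap. Their polynomials then differ by $O(\omega)$ near $x$. Fix standard $C_1$ and $\theta>0$. For $|s|\le C_1$, join $x$ to $x+hs$ by a fixed number of equal steps shorter than $ch$. If all points of this progression lie in $\ns Y_j\setminus B_j$, then $\alpha_j-Q_x=O(\omega)$ at $x+hs$. By Markov's inequality there is a set $B_j'\supseteq B_j$ with $|B_j'|\le C_2\beta$ such that, for $x\in\ns Y_j\setminus B_j'$, this estimate holds on a fraction at least $1-\theta$ of $B(x,C_1h)$. Here $C_2$ depends only on $C_1$, $\theta$ and the dimensions.

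Take a typical $m\in\ns E$ with $x_j\notin B_j'$ for all $j\ne1$. Use coordinates $(x,y)$ in which $\pi_1(x,y)=x$ and $m=(x_1,0)$. Let $P(x,y)$ be the Taylor polynomial of the $dx$-part of $-\sum_{j\ne1}\pi_j^*Q_{x_j}$. Choose $C_1$ large and $\theta$ small, in terms of the maps $\pi_j$ only. Then
$$\alpha_1(x)=P(x,y)+O(\omega)$$
holds at $m$ and on $9/10$ of the box $|x-x_1|,|y|\le h$. Hence $P(x,y)-P(x,y')$ is $O(\omega)$ on a set of positive relative measure, and therefore on the whole box. The polynomial $P(x,0)$ now shows that $x_1\notin B_1$.

The same holds for every index. Lemma \ref{paths} gives
$$\delta\beta\le\sum_{i\ne j}|\ns E\cap\pi_i^{-1}B_i\cap\pi_j^{-1}B_j'|\le k^2\bigl(\epsilon\,C_2^{1/2}\beta+C_\epsilon C_2\beta^2\bigr).$$
Choose $\epsilon$ and then $\kappa$ small, independently of $h$ and $K$. This forces $\beta=0$. By the progression argument, for almost every $x\in\ns Y_j$ we have
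\begin{equation}\label{approx}
\alpha_j-Q_x=O(\omega)\quad\text{at $x$ and almost everywhere near }x.
\end{equation}

We may take $x\mapsto Q_x$ internal and constant on the cubes of a grid of side $h$. To do so, choose on each cube a polynomial with coefficients at most $CKh^{-1/2}$ and error at most $C\omega$ on half of the cube, with $C\ge1$ within a factor two of its least value.

\emph{Step 2: $\cP(\epsilon h,K)$ holds for some standard $\epsilon\le1/2$.} Put $v_j(x)=(\alpha_j-Q_x)(x)/\omega$ on $\ns Y_j$ and $v_j=0$ elsewhere. This is finite almost everywhere. Let $m\in\ns E$ be typical. By (\ref{approx}), the form
\begin{equation}\label{poly}
\omega^{-1}\sum_j\pi_j^*Q_{x_j}
\end{equation}
is finite at almost every $m'$ near $m$. So it is within $o(1)$ of a polynomial in $(m'-m)/h$ with finite coefficients. By part 4 of lemma \ref{smooth}, $\sum\pi_j^*v_j$ is $\cL(h)$-measurable on $\ns E$. By corollary \ref{pairind}, its terms are pairwise independent given $\cL(h)$. Lemma \ref{const} shows that each term is $\cL(h)$-measurable on $\ns E$. Since $\pi_j^*$ is injective and all fibres over $Y_j$ meet $E$ in positive measure, $v_j$ is $\cL(h)$-measurable.

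Thus $v_j$ is a limit in measure of $O(1/h)$-Lipschitz functions. Also, the polynomials of nearby cubes differ by $O(\omega)$. It follows that, for $x'$ near $x$, moving $x'$ by at most $\epsilon h$ changes $(\alpha_j-Q_x)(x')/\omega$ by an amount which tends to zero in measure as $\epsilon\to0$. This is valid whenever the old and new points have distributions with bounded densities, as they do below.

Let $\Delta$ denote the additive difference operator. Fix a finite $u\in\ns\R^n$ and put
$$s_j(m)=d\pi_j(m)u,\qquad w_j(m)=\omega^{-1}\Delta^{N+1}_{hs_j(m)}\alpha_j(x_j).$$
Apply $\Delta_{hu}^{N+1}$ to $\omega^{-1}\sum\pi_j^*(\alpha_j-Q_{x_j})$, keeping the polynomials fixed. On $\ns E$ this form is the negative of (\ref{poly}), so the result is infinitesimal. Since $\pi_j(m+ihu)=x_j+ihs_j(m)+o(h)$, we obtain
$$\sum_jd\pi_j(m)^*w_j(m)=0\quad\text{almost everywhere on }\ns E.$$

Approximating $s_j$ by standard step functions shows that the $w_j$ are pairwise independent given $\cL(1)$. By lemma \ref{const} they are $\cL(1)$-measurable on $\ns E$. In particular $w_j(m+hu)=w_j(m)$ almost everywhere there. Now integrate over $u$ and use that $d\pi_j$ is onto. We get
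\begin{equation}\label{diff}
\Delta_{hs}^{N+2}\alpha_j(x)=o(\omega)\quad\text{for almost all $x\in\ns Y_j$ and finite }s.
\end{equation}

For almost every $x$, the function $s\mapsto(\alpha_j-Q_x)(x+hs)/\omega$ represents a standard measurable function on $\R^{n_j}$, because $v_j$ is $\cL(h)$-measurable. Its differences of order $N+2$ vanish almost everywhere. By the classical theorem on Fr\'echet's functional equation, it agrees almost everywhere with a polynomial of degree at most $N+1$. By (\ref{diff}) the agreement holds at $s=0$ too.

Add to $Q_x$ the terms of degree at most $N$ of this polynomial, multiplied by $\omega$ and evaluated at $s=(x'-x)/h$. The new polynomial has coefficients at most $C_xKh^{-1/2}$, with $C_x$ standard. For standard $\epsilon>0$, its error is at most $C_x\epsilon^{N+1}\omega$ at $x$ and almost everywhere on $B(x,\epsilon h)$. Hence $x\in G_j(\epsilon h,K)$ for all small enough standard $\epsilon$. This proves step 2.

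\emph{Step 3: conclusion.} By overspill there is a standard $h_0>0$ such that, for all $h\le h_0$ and all $K$, the statement $\cP(h,K)$ implies $\cP(h',K)$ for some $h'\le h/2$. For a large standard $K$ the statement $\cP(h_0,K)$ holds with $Q=0$. Hence $\cP(h,K)$ holds for some infinitesimal $h$.

Apply step 1 with these values. For almost every $m\in\ns E$, the form $\sum\pi_j^*Q_{x_j}$ and its Taylor polynomial are $O(h^N)$ near $m$. So its $N_0$-jet at $m$ is $O(h^2)$. Let $\hat A_{j,x}\in\ns\cA_j$ be the form whose $l$-jet at $x$ is closest to that of $Q_x$. By lemma \ref{finite}, almost everywhere on $\ns E$ we have
$$(\hat A_{j,x_j})_j\in\ns\cA+O(h^2),\qquad\alpha_1(x_1)=\hat A_{1,x_1}(x_1)+o(1).$$

Apply lemma \ref{popular}, by transfer, with $t=h$. Take $\mu_{j,x}$ to be the point mass at $\hat A_{j,x}$ for $x\in\ns Y_j$, and zero otherwise. We get one $A\in\ns\cA_1$ with $\alpha_1=A+o(1)$ on a subset of $\ns Y_1$ of positive measure. Since $\alpha_1$ is bounded, $|A|$ is finite. The standard part of $A$ has the required property.
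\end{proof}

\subsection{Passing to larger scales}

\begin{lemma}\label{step} Let $r$ be infinitesimal and let $f_j\in F_j(r)$ be bounded. If $f_1\perp F_1(r')$ for all scales $r'\gg r$, then $T(f_1,\dots,f_k)=0$.
\end{lemma}

\begin{proof} Suppose not. The components of $f_1$ inherit the orthogonality assumption, because $H(A,r')\subseteq H(A,r)$. Passing to components and using (\ref{res}), we may assume that $f_j\in H(A_j,r)$ with $(A_j)\in\ns\cA$. By lemma \ref{smooth}, $r^2dA_j$ has a standard part $\Omega_j$. For $s\in\R^{n_j}$ put
$$U_j(s)g(x)=e\Bigl(-\int_x^{x+rs}A_j\Bigr)g(x+rs).$$
These are unitary operators on $H(A_j,r)$, and they commute with multiplication by standard functions. By Stokes' theorem, $U_j(s)U_j(s')$ equals $U_j(s+s')$ times the function $e(-\Omega_j(s,s')/2)$. If $g$ is $(A_j,r)$-smooth, then $U_j(s)g(x)$ is $O(1)$-Lipschitz in $s$ on bounded sets.

Take a separable invariant $L_\infty(X_j)$-submodule which contains $f_j$ and is generated by $(A_j,r)$-smooth functions. Write it as a direct integral of Hilbert spaces $\cH_{j,x}$ with scalar products $(\bar gg')^\circ(x)$. Each $\cH_{j,x}$ carries a continuous projective representation $U_j$ of $\R^{n_j}$. Define
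$$T_m(g_1,\dots,g_k)=\Bigl(\prod_jg_j\circ\pi_j\Bigr)^\circ(m),$$
first on countable dense sets of such functions. For almost every $m$ this form has two properties.

(i) For every $i$, it extends to a bounded bilinear form on $\cH_{i,x_i}\times\bigotimes_{j\ne i}\cH_{j,x_j}$, with the Hilbert tensor product. This follows from the Cauchy--Schwarz inequality and (\ref{indep}) for the indices $j\ne i$.

(ii) For every $u\in\R^n$, it is invariant under the simultaneous action of the operators $U_j(d\pi_j(m)u)$. Indeed, the translation $m\mapsto m+ru$ does not change weak standard parts. The integrals of the forms $\pi_j^*A_j$ from $m$ to $m+ru$ add up to zero. The image of this segment under $\pi_j$ is within $O(r^2)$ of the straight segment in direction $d\pi_j(m)u$, and the area between them is $O(r^3)$. So straightening it causes an error $o(1)$.

We next decompose $\cH_{j,x}$. If $s$ is outside the radical of $\Omega_j(x)$, the commutation relation makes the spectrum of $t\mapsto U_j(ts)$ translation invariant. By separability this group has no eigenvectors. On the radical, $U_j$ is an ordinary representation which commutes with all the $U_j(s)$. From its spectral measure remove the atoms, then the lines of positive remaining mass, then the planes, and so on.

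This splits $\cH_{j,x}$ into countably many invariant pieces. Each piece has a subspace $D$ of the radical and a functional $\xi$ on $D$ such that
\begin{itemize}
\item $U_j(s)=e(\xi(s))$ on the piece for $s\in D$, and
\item $t\mapsto U_j(ts)$ has no eigenvector in the piece for $s\notin D$.
\end{itemize}
By the Lusin--Novikov theorem \cite[18.10]{Ke}, the pieces can be enumerated measurably in $x$.

There are therefore pieces $g_j$ of the $f_j$, with data $(D_j(x),\xi_j(x))$, such that $T_m(g_1,\dots,g_k)\ne0$ on a set $E$ of positive measure. Let $m\in E$, and suppose that $d\pi_i(m)u\in D_i$ for one index $i$. By (i) and (ii), the group $\bigotimes_{j\ne i}U_j(t\,d\pi_j(m)u)$ has an eigenvector in the tensor product of the pieces. A convolution with a continuous measure is continuous, so each factor has an eigenvector. Hence $d\pi_j(m)u\in D_j$ for all $j$.

Thus the spaces $\pi_j^*D_j^\perp$ coincide on $E$. By lemma \ref{paths}, $D_j(x_j)=\R^{n_j}$ almost everywhere on $E$. In particular the analytic form $\Omega_1$ vanishes identically. The $\xi_j$ are now $1$-forms, and (ii) gives $\sum\pi_j^*\xi_j=0$ on $E$.

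By proposition \ref{rigid}, $\xi_1$ agrees with some $\alpha\in\cA_1$ on a set $Y$ for which $g=1_Yg_1\ne0$. Put $A'=A_1+\alpha/r$, so that $|dA'|=o(r^{-2})$. For every standard $K$ we have $R_{A',Kr}\,g=g$. Since $(f_1,g)=\|g\|_2^2$, this gives $\|R_{A',Kr}f_1\|_2\ge\|g\|_2$. By overspill there is an infinite $K$ with
$$Kr\le1,\qquad|dA'|\le(Kr)^{-2},\qquad\|R_{A',Kr}f_1\|_2\ge\|g\|_2/2.$$
By lemma \ref{smooth}, $f_1$ is not orthogonal to $H(A',Kr)$. This is a contradiction.
\end{proof}

The scales are not well ordered, so lemma \ref{step} cannot simply be iterated. We also need a bound that is uniform in the scale.

\begin{lemma}\label{uniform} For every $\delta>0$ there is $\eta>0$ such that the following holds at every scale $r$. If $f_j\in F_j(r)$, $|f_j|\le1$ and $|T(f_1,\dots,f_k)|\ge\delta$, then $\|P_{A,r}f_1\|_2^2\ge\eta$ for some $A\in\ns\cA_1$.
\end{lemma}

\begin{proof} Write $f_{j,A}$ for the components of $f_j$, and put $p_{j,A}=(|f_{j,A}|^2)^\circ$. Each $H(A,r)$ is a module over the standard bounded functions. So distinct components satisfy $(f_{j,A}\overline{f_{j,A'}})^\circ=0$, and $\sum_Ap_{j,A}\le1$.

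Keep finitely many components of each $f_j$, so that still $|T|\ge\delta/2$. By (\ref{res}), for some standard $C$ only the tuples with $|\sum_{j<k}L_jA_j|\le C/r$ contribute. Let $G$ be the sum of $\prod_{j<k}f_{j,A_j}(x_j)$ over these tuples $(A_1,\dots,A_{k-1})$. The Cauchy--Schwarz inequality and (\ref{indep}) give
$$c\delta^2\le\int_M|G|^2=\int_M\sum\prod_{j<k}p_{j,A_j}(x_j)\,dm,$$
where $c>0$ depends only on the setting. Apply lemma \ref{popular} with $t=C/r$ to the measures that put mass $p_{j,A}(x)$ at $A$. A ball of radius $C/r$ contains the form of at most one component, which proves the lemma.
\end{proof}

\subsection{The weak continuity theorem}

\begin{theorem}\label{main} Analytic $\sigma$-algebras $\cB_1,\dots,\cB_k$ are weakly independent if and only if they are free.
\end{theorem}

\begin{proof} One direction is lemma \ref{nec}. For the other we use the local setting and induction on $k$. The case $k=1$ is trivial, and $k=2$ is corollary \ref{pairind} with $r=1$. Let $k\ge3$. Subfamilies of a free family are free, so the previous two parts apply.

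Fix internal functions $f_j$ with $|f_j|\le1$. Let $f_j^r$ be the projection of $f_j$ onto $F_j(r)$, and put $\tau(r)=T(f_1^r,\dots,f_k^r)$. By transfer, each $f_j$ is infinitesimally close in $L_2$ to an internal smooth function. So $\tau(r)=T(f_1,\dots,f_k)$ for all small enough $r$. We show that $\tau$ is constant.

\emph{The function $\tau$ has no jumps.} Let $I$ be a non-empty proper initial segment of the set of scales, possibly external. Monotone nets of projections converge strongly. So $f_j^r$ has a limit $f_j^-$ as $r$ increases in $I$, and a limit $f_j^+$ as $r$ decreases in the complement. Both lie in $F_j(r)$ for all $r\in I$, and their difference is orthogonal to $F_j(r)$ for all $r\notin I$. We claim that $T$ takes the same value on these two tuples.

Otherwise, by telescoping and renumbering, there are functions $g_j\in\bigcap_{r\in I}F_j(r)$ with $|g_j|\le1$ such that
$$T(g_1,\dots,g_k)\ne0,\qquad g_1\perp F_1(r)\ \text{ for all }r\notin I.$$
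All elements of $I$ are infinitesimal, since otherwise $g_1\in F_1(1)$ and so $g_1=0$. Let $\rho\in I$. By lemma \ref{step} there is $r\in I$ with $r\gg\rho$. Apply lemma \ref{uniform} at scale $r$, and take $a=R_{A,\epsilon r}g_1$ with $\epsilon$ small and standard. We obtain $A\in\ns\cA_1$ and an internal function $a$ with
$$|a|\le1,\qquad|da-2\pi i\,aA|\le1/\rho,\qquad\Bigl|\int g_1\bar a\Bigr|\ge\eta/2,$$
where $\eta$ does not depend on $\rho$. The set of scales $\rho$ for which such $A$ and $a$ exist is internal and contains $I$. The set $I$ is bounded and closed under doubling, so it is not internal. Hence $A$ and $a$ exist for some $\rho\notin I$. This contradicts $g_1\perp F_1(\rho)$.

\emph{The function $\tau$ varies slowly with the energy.} Put $\mathcal E(r)=\sum_j\|f_j^r\|_2^2$, which is bounded and non-increasing. Suppose that $r<r'$ and $\mathcal E(r)-\mathcal E(r')\le\kappa$. Write $f_j^r=f_j^{r'}+b_j$, so that $|b_j|\le2$, $\|b_j\|_2^2\le\kappa$ and $b_j\perp F_j(r')$. Expand $\tau(r)$. The terms with exactly one or two factors $b_j$ vanish by lemma \ref{pair}.

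Consider a term containing $b_1,b_2,b_3$. Let $u=|b_1|1_{\{|b_1|>\epsilon\}}$, so that $\|u\|_1\le\kappa/\epsilon$. By lemma \ref{paths},
$$\int\varphi|b_1b_2b_3|\le\epsilon\int\varphi|b_2b_3|+2\int\varphi\,u|b_2|\le C\epsilon\kappa+C_\epsilon'\kappa^{3/2}.$$
Since $\epsilon$ is arbitrary, $|\tau(r)-\tau(r')|\le\kappa\,\gamma(\kappa)$, where $\gamma(\kappa)\to0$ as $\kappa\to0$.

Now divide the scales into at most $C/\kappa$ intervals according to the value of $\lfloor\mathcal E(r)/\kappa\rfloor$. On each interval $\tau$ varies by at most $\kappa\gamma(\kappa)$, and it has no jumps between them. Letting $\kappa\to0$ shows that $\tau$ is constant.

It remains to compute $\tau(1)$. Suppose that components in the spaces $H(A_j,1)$ give a non-zero contribution. By (\ref{res}), the tuple $(A_j)$ is within $O(1)$ of $\ns\cA$. By lemma \ref{smooth}, all $dA_j$ are $O(1)$. Then (\ref{inj}) shows that all $A_j$ are $O(1)$. So only the components $f_j^\circ$ contribute, and
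$$T(f_1,\dots,f_k)=T(f_1^\circ,\dots,f_k^\circ).$$
This is the weak continuity of $T$.
\end{proof}

For analytic fields and bounded functions, the next corollary removes the restrictions of \cite{JMR} on the number of factors and on the dimension.

\begin{corollary}[Multilinear compensated compactness] Let $Z_1,\dots,Z_k$ be nowhere vanishing analytic vector fields on an open subset of $\R^n$. The following are equivalent.
\begin{enumerate}
\item The system $Z_ju_j=0$, $\sum_ju_j=0$ has only constant local analytic solutions.
\item If $f_{j,i}$ and $Z_jf_{j,i}$ are bounded in $L_\infty$ and $f_{j,i}\to f_j$ as distributions, then $\prod_jf_{j,i}\to\prod_jf_j$ as distributions.
\end{enumerate}
\end{corollary}

\begin{proof} Both statements are local. In flow box coordinates $(x,t)$ for $Z_j$, the functions $f_{j,i}$ are uniformly Lipschitz in $t$. So they are uniformly approximated by finite sums $\sum_s\psi_s(t)f_{j,i}(x,t_s)$, with a fixed partition of unity $\psi_s$. If 1 holds, theorem \ref{main} applies to the products of these terms along subsequences, which gives 2. If 1 fails, multiply the functions in lemma \ref{nec} by a smooth cutoff.
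\end{proof}

\subsection{Weakly random $\sigma$-algebras}

Let $V$ be an analytic manifold with a probability measure as before. The cut norm of a kernel $W$ on $V\times V$ is
$$\|W\|_\square=\sup_{|f|,|g|\le1}\Bigl|\int W(x,y)f(x)g(y)\Bigr|.$$

\begin{theorem}\label{wr} An analytic $\sigma$-algebra $\cB$ on $V\times V$ is weakly random if and only if there is no connected open set $U_1\times U_2$ on which a $\cB$-measurable function equals a non-constant analytic function $a(x)+b(y)$.
\end{theorem}

\begin{proof} The condition says that $\cB$ and the two coordinate $\sigma$-algebras are free. Assume it, and let $W_i$ be a bounded sequence of $\cB$-measurable kernels tending weakly to zero. Any test functions $f_i,g_i$ converge weakly along a subsequence. By theorem \ref{main}, $\int W_if_ig_i\to0$ along it. Hence $\|W_i\|_\square\to0$.

Conversely, let the real $\cB$-measurable function $c$ equal $a(x)+b(y)$ on $U_1\times U_2$. A subsequence of the kernels $e(tc)$, $t\to\infty$, has a weak limit which vanishes on $U_1\times U_2$. The test functions $1_{U_1}e(-ta)$ and $1_{U_2}e(-tb)$ show that it does not converge in the cut norm.
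\end{proof}

The same proof works on $V^q$, with test functions $f_1(x_1)\cdots f_q(x_q)$ and sums $a_1(x_1)+\dots+a_q(x_q)$. The next corollary shows that the difference between the sphere and the circle does not depend on symmetry.

\begin{corollary} Let $V$ be a compact connected analytic Riemannian manifold of dimension at least two. The graphons on $V$ that depend only on the distance form a compact set in the cut norm.
\end{corollary}

\begin{proof} The distance $\varrho$ is analytic off the diagonal and the cut locus. If $a(x)+b(y)$ is locally a function of $\varrho$, then $da(x)$ is parallel to $d_x\varrho(x,y)$. As $y$ varies, the latter runs through an open set of directions. So $da=0$, and similarly $db=0$. Theorem \ref{wr} and weak compactness finish the proof.
\end{proof}

\subsection{Configurations on the sphere}

Let $n\ge2$ and $p_1,\dots,p_k\in S^n$. The density of this configuration is
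$$t(f_1,\dots,f_k)=\int_{SO(n+1)}\prod_jf_j(gp_j)\,dg.$$
Let $C_\ell$ be the Gegenbauer polynomial of degree $\ell$ for $S^n$, normalized by $C_\ell(1)=1$.

\begin{theorem} The density $t$ is weakly continuous on functions bounded by $1$ if and only if the matrix $\bigl(C_\ell(p_i\cdot p_j)\bigr)_{i,j}$ is non-singular for every $\ell\ge1$.
\end{theorem}

\begin{proof} For real spherical harmonics $Y_j$ of degree $\ell$, the Funk--Hecke formula gives
\begin{equation}\label{funk}
\int\Bigl|\sum_jY_j(gp_j)\Bigr|^2dg=\sum_{i,j}C_\ell(p_i\cdot p_j)(Y_i,Y_j).
\end{equation}
In particular the matrices are positive semidefinite. Let $c\ne0$ be a real vector in the kernel of one of them, and let $Y\ne0$ have the corresponding degree. Then $\sum c_jY(gp_j)=0$. The functions $e(\lambda c_jY)$ have density $1$, while at least one of them tends weakly to zero as $\lambda\to\infty$.

Suppose that all the matrices are non-singular. The case $\ell=1$ gives $p_i\ne\pm p_j$ for $i\ne j$. Since $\mathfrak{so}(n)$ is a maximal subalgebra of $\mathfrak{so}(n+1)$, the maps $g\mapsto gp_j$ satisfy (H) everywhere. Let $\sum u_j=0$ be a local identity as in the definition of freeness. By lemma \ref{finite}, relations form a locally constant sheaf. So the relation $(du_j)$ extends to the simply connected group $\mathrm{Spin}(n+1)$.

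The extended forms are closed and vanish along the fibres of the maps $g\mapsto gp_j$, which are connected. Hence they are the differentials of functions $a_j(gp_j)$ with constant sum. Expand the $a_j$ in spherical harmonics. Different degrees give orthogonal functions of $g$, so (\ref{funk}) shows that all components of degree $\ell\ge1$ vanish. Thus the $u_j$ are constant, and theorem \ref{main} applies.
\end{proof}

Since $C_\ell(s)\to0$ for $|s|<1$, only finitely many matrices have to be checked. For example, take an equilateral triangle on $S^2$ with inner products $s$. Its density is weakly continuous exactly when no Legendre polynomial takes the value $-1/2$ at $s$. An orthonormal basis fails this test at $\ell=2$.

We close with the quantitative problem, which is solved in \cite{C1,C2} in the cases treated there.

\begin{question} Let $\pi_1,\dots,\pi_k$ be analytic submersions that generate free $\sigma$-algebras. For functions bounded by $1$, is $|T(f_1,\dots,f_k)|$ at most a constant times a positive power of a negative order Sobolev norm of $f_1$?
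\end{question}

\begin{thebibliography}{99}

\bibitem{Ca} S. Campanato, Propriet\`a di una famiglia di spazi funzionali, \emph{Ann. Scuola Norm. Sup. Pisa} 18 (1964).

\bibitem{CS} D. Castro-Silva, Geometrical sets with forbidden configurations, arXiv:2102.10018.

\bibitem{Chi} A. Chirvasitu, Prescribed graphon symmetries and flavors of rigidity, arXiv:2206.11997.

\bibitem{C1} M. Christ, On trilinear oscillatory integral inequalities and related topics, arXiv preprint (2020).

\bibitem{C2} M. Christ, On implicitly oscillatory quadrilinear integrals, arXiv preprint (2022).

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, Singular and maximal Radon transforms: analysis and geometry, \emph{Ann. of Math.} 150 (1999).

\bibitem{Ge} P. G\'erard, Microlocal defect measures, \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{He} A. H\'enaut, Syst\`emes diff\'erentiels, nombre de Castelnuovo et rang des tissus de $\mathbb C^n$, \emph{Publ. RIMS} 31 (1995).

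\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Trilinear compensated compactness and nonlinear geometric optics, \emph{Ann. of Math.} 142 (1995).

\bibitem{Ka} M. Kashiwara, \emph{$D$-modules and Microlocal Calculus}, American Mathematical Society, 2003.

\bibitem{Ke} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LW} P. A. Loeb and M. Wolff (eds.), \emph{Nonstandard Analysis for the Working Mathematician}, 2nd ed., Springer, 2015.

\bibitem{LSz} L. Lov\'asz and B. Szegedy, The automorphism group of a graphon, arXiv:1406.4958.

\bibitem{Sz} B. Szegedy, Limits of kernel operators and the spectral regularity lemma, \emph{European J. Combin.} 32 (2011).

\bibitem{Tao} T. Tao, Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets, \emph{Contrib. Discrete Math.} 10 (2015).

\bibitem{Ta} L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

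\end{thebibliography}

\end{document}
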